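\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,mathrsfs,a4wide,hyperref}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\af}{\mathfrak{a}}
\newcommand{\jf}{\mathfrak{j}}
\newcommand{\rhobar}{\overline{\rho}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\ad}{\mathrm{ad}^0}
\newcommand{\CC}{\mathscr{C}}
\newcommand{\TT}{\mathscr{T}}
\newcommand{\Xtri}{X_{\mathrm{tri}}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}

\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{corollary}[subsection]{Corollary}
\newtheorem{lemma}[subsection]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[subsection]{Definition}
\newtheorem{remark}[subsection]{Remark}

\title[Connected components of deformation spaces and eigencurves]{A local--global principle for connected components of Galois deformation spaces and eigencurves}
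\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We determine the connected components of the space of all finitely ramified $p$-adic lifts of a mod $p$ Galois representation of a number field, assuming that it has large image and is not totally even. Two lifts are joined by a chain of $p$-adic families if and only if they are so joined at every place. We prove a similar result for the eigencurve.
\end{abstract}
\maketitle

\section{Introduction}
The members of a connected $p$-adic family of Galois representations are congruent to one another. This paper is about the converse problem: which congruent representations can be joined by families in characteristic zero?

We first recall what is known over local fields. Let $K$ be a number field, let $\F$ be a finite field of characteristic $p\nmid n$, and put $\OO=W(\F)$. Fix a continuous representation $\rhobar:G_K\to\GL_n(\F)$, with $n\ge2$, and a finitely ramified character $\psi:G_K\to\OO^\times$ lifting $\det\rhobar$. Lifts have determinant $\psi$ unless we say otherwise. For a finite place $v$, let $X_v$ be the rigid generic fibre of the universal lifting ring of $\rhobar|_{G_v}$. Points of rigid spaces are $\overline{\Q}_p$-points, and connected and irreducible components are always geometric.

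B\"ockle, Iyengar and Pa\v{s}k\=unas \cite[Theorem 1.5]{BIP} (for $v|p$) and Shotton \cite[Theorem 2.5]{Sho} (for $v\nmid p$) have shown the following:
\begin{theorem}\label{local}
The space $X_v$ is an equidimensional local complete intersection. If $v\nmid p$ it has dimension $n^2-1$. If $v|p$ it is irreducible, of dimension $(n^2-1)(1+[K_v:\Q_p])$.
\end{theorem}

Now let $T$ be a finite set of finite places, containing those above $p$ and those where $\rhobar$ or $\psi$ ramifies. Write $R(T)$ for the universal ring of deformations unramified outside $T\cup\infty$, and $X_T$ for its generic fibre. Put $\pi_0(X_\infty)=\varinjlim_T\pi_0(X_T)$. Restriction to decomposition groups gives a map
\[\mathrm{loc}:\pi_0(X_\infty)\longrightarrow \sideset{}{'}\prod_{v\nmid p}\pi_0(X_v),\]
where the product is restricted with respect to the components containing the unramified lifts. Our main result is:

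\begin{theorem}\label{main}
Assume that:
\begin{enumerate}
\item $p>2n+2$.
\item The image of $\rhobar$ contains $\SL_n(\F)$.
\item There is $\sigma_0\in G_K$ such that $\rhobar(\sigma_0)$ has distinct eigenvalues $\lambda_1,\dots,\lambda_n\in\F$, and $\lambda_i/\lambda_j=\omega(\sigma_0)$ exactly when $(i,j)=(1,2)$. Here $\omega$ is the mod $p$ cyclotomic character.
\item Either $K$ has a complex place, or some complex conjugation has non-scalar image under $\rhobar$.
\end{enumerate}
Then $\mathrm{loc}$ is a bijection.
\end{theorem}

The families can also be required to satisfy conditions at $p$. Take $K=\Q$, $n=2$ and $\rhobar$ odd. Let $\CC_N$ be the part of the reduced eigencurve \cite{CM,Buz} of tame level $N$ on which the residual representation is $\rhobar$ and the tame nebentypus has order prime to $p$. We omit the Hecke operators at primes dividing $N$, so that $\CC_N\subset\CC_{N'}$ when $N|N'$. After a twist which normalises the determinant, a point of $\CC_N$ gives a point of $X_\ell$ for each $\ell\neq p$, and a point of the trianguline variety $\Xtri$ of $\rhobar|_{G_p}$ (see \ref{eigsetup}).

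\begin{theorem}\label{eigen}
Suppose that $p\ge7$, that the image of $\rhobar$ contains $\SL_2(\F)$, and that the semisimplification of $\rhobar|_{G_p}$ is not a twist of $1\oplus1$ or $1\oplus\omega$. Let $x,y\in\CC_N$ lie over the same connected component of $X_\ell$ for each $\ell|N$, and over a common irreducible component of $\Xtri$. Then $x$ and $y$ lie on the same connected component of $\CC_{N'}$, for some multiple $N'$ of $N$.
\end{theorem}

\begin{corollary}\label{cor}
Keep these hypotheses on $\rhobar$, and suppose that it arises from a newform $f\in S_k(\Gamma_0(N))$, with $N$ squarefree and prime to $p$. Let $\CC$ be the union of the $\CC_{N'}$ with $N'$ squarefree.
\begin{enumerate}
\item Any two ordinary points of $\CC$ with congruent $U_p$-eigenvalues lie on the same connected component.
\item If $f$ is not ordinary and $2\le k\le p-1$, then its two $p$-stabilisations lie on the same connected component of $\CC$.
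\item If $f$ is ordinary, $p\ge11$, $4\le k\le p-3$ and $\rhobar|_{G_p}$ is not split, then $\CC$ has exactly two connected components: the locus of slope zero and the locus of positive slope.
\end{enumerate}
\end{corollary}

\begin{remark}
We do not determine the components at a fixed level, and we give no bound for the auxiliary level. In Theorem \ref{eigen} the conditions at $\ell|N$ are necessary. At $p$ the obvious necessary condition is that $x$ and $y$ lie over the same \emph{connected} component of $\Xtri$. Our proof allows us to pass between irreducible components of $\Xtri$ only when they meet in codimension one.
\end{remark}

\subsection{The technical hypotheses}
Hypothesis (4) says that the expected dimension of $X_T$ is positive. The other three are used to choose auxiliary primes. Given (1) and (2), hypothesis (3) is mild. For $n=2$ it holds if $[K(\zeta_p):K]\nmid4$: take a square in $G_K$ on which $\omega\ne\pm1$, and multiply it by a suitable element of the commutator subgroup. For $n\ge3$, a count of the excluded eigenvalues shows that it holds if $[K(\zeta_p):K]>2$ and $\#\F$ is large compared with $n$. Theorem \ref{main} makes no assumption on $\rhobar$ at the finite places, and assumes neither automorphy nor that $X_T$ has its expected dimension.

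\subsection{Sketch of proof}
At a suitable auxiliary prime $w$ the local deformation space is given by an equation $N_wf_w=0$, where $N_w$ is the monodromy. At a zero of $f_w$ we can leave a family which is unramified at $w$ and continue along one which is Steinberg at $w$. We call this raising the level. The Chebotarev density theorem provides such zeros arbitrarily close to given points.

Write the global deformation space as the zero locus of functions $g_1,\dots,g_m$ on the product $U$ of the local spaces and a polydisc. We show that by raising the level repeatedly we can replace the $g_i$ by close approximations to essentially \emph{any} $m$ functions which vanish at two given points, while moving these points very little. It remains to choose functions whose zero locus contains a path between the two points, in a way which survives small perturbations. We obtain them by approximating analytic curves in $U$ by algebraic curves.

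Section \ref{primes} constructs the auxiliary primes. Section \ref{raising} introduces local conditions and level raising, and Section \ref{equations} shows how to prescribe the equations. We construct paths in Section \ref{paths} and deduce the results stated above in Section \ref{end}.

\subsection{Other approaches}
Intersections of old and new components of eigencurves were studied by Paulin \cite{Pau} and Newton \cite{New}, and intersections of Hida families by Emerton, Pollack and Weston \cite{EPW} and Kramer-Miller \cite{KM}. These works concern individual crossings. Liu, Truong, Xiao and Zhao \cite{LTXZ} prove that the spectral curve has finitely many irreducible components when $\rhobar|_{G_p}$ is reducible and very generic, and we use their theorem for Corollary \ref{cor}(3). We know of no earlier result which joins two arbitrary given components.

Our auxiliary primes are those of Ramakrishna \cite{Ram}, in the form given for $\GL_n$ in \cite{CHT}. Khare and Ramakrishna \cite{KR} studied the deformation rings which are Steinberg at such primes. The first step in the proof of Theorem \ref{prescribe} adapts the two-prime argument of Khare, Larsen and Ramakrishna \cite{KLR}. The idea of prescribing a presentation by means of auxiliary primes appears in the work of Ozaki \cite{Oza} and Iorga \cite{Ior}, where the number field varies.

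\subsection{Examples}
Take two semistable elliptic curves over $K$ with isomorphic, surjective mod $p$ representations, where $p\ge7$. By Theorem \ref{main} and Lemma \ref{unip}, their Tate modules are joined by a chain of finitely ramified families.

Corollary \ref{cor}(2) applies to every semistable elliptic curve over $\Q$ with good supersingular reduction at $p\ge11$. Part (3) applies to $\Delta$ with $p=17$. There the local representation is not split because there is no companion form of weight $6$ and level one \cite{Gro}.

\section{Notation and auxiliary primes}\label{primes}
We assume hypotheses (1)--(3) of Theorem \ref{main} throughout. Let $\chi$ be the cyclotomic character, let $\ad$ be the trace zero adjoint representation of $\rhobar$, and put $M=\ad(1)$. Both $\ad$ and $M$ are simple $\F_p[G_K]$-modules with endomorphism ring $\F$, since this is true of the adjoint representation of $\SL_n(\F)$. They are not isomorphic, since $\omega\neq1$. We have $H^1(\SL_n(\F),\ad)=0$ by \cite{GHTT}. We write $G_T$ for the Galois group of the maximal extension of $K$ unramified outside $T\cup\infty$.

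Coefficient rings are complete Noetherian local $\OO$-algebras with residue field $\F$. A \emph{small extension} is a surjection $B'\to B$ of such rings whose kernel $\F\epsilon$ has length one. The letter $E$ denotes a finite extension of $E_0=\OO[1/p]$.

A prime $w\nmid p$ is \emph{nice} if $\rhobar$ and $\psi$ are unramified at $w$, the matrix $\rhobar(\mathrm{Frob}_w)$ has eigenvalues $\lambda_1,\dots,\lambda_n$, and the norm $q_w$ of $w$ reduces to $\omega(\sigma_0)$. Choose a Frobenius lift $\phi$ and a generator $\tau$ of tame inertia at $w$. For a lift $r$ of $\rhobar|_{G_w}$, let $\alpha_i$ be the eigenvalue of $r(\phi)$ lifting $\lambda_i$, and put $f_w=\alpha_1/\alpha_2-q_w$.

\begin{lemma}\label{nice}
In an eigenbasis for $r(\phi)$ we have $r(\tau)=1+N_wE_{12}$, with $N_wf_w=0$. The lifting ring at $w$ is a power series ring in $n^2-2$ variables over $\OO[[N_w,f_w]]/(N_wf_w)$.
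\end{lemma}
\begin{proof}
Every lift is tame. By induction along small extensions we may suppose that $r(\tau)=1+N_wE_{12}+\epsilon X$ with $X_{12}=0$. The relation $\phi\tau\phi^{-1}=\tau^{q_w}$ says exactly that $N_wf_w=0$ and $(\lambda_i/\lambda_j-q_w)X_{ij}=0$ for all $i,j$. Hence $X=0$.
\end{proof}

Let $\mu$ be a linear form on $H^1(G_T,M)$. A nice prime $w\notin T$ is \emph{of type $\mu$} if the kernel of $H^1(G_T,M)\to H^1(G_w,M)$ is $\ker\mu$.

\begin{lemma}\label{cheb}
For every $\mu$, the elements $f_w$, for $w$ nice of type $\mu$, are dense in the maximal ideal of $R(T)$.
\end{lemma}
\begin{proof}
Put $R=R(T)$. Let $\rho$ be the universal deformation and let $G'$ be the closed commutator subgroup of $G_T$. We first show that $\rho(G')=\SL_n(R)$. This holds modulo $\m$, since $\SL_n(\F)$ is perfect. The image of $G'\cap\ker\rhobar$ in $\ad\otimes\m/(p,\m^2)$ is $\ad\otimes W$ for a subspace $W$. If $W$ were proper, some non-zero class in $H^1(G_T,\ad)$ would vanish on $G'\cap\ker\rhobar$. Inflation--restriction rules this out, because $H^1(\SL_n(\F),\ad)=0$ and $(\ad)^{G'}=0$. As $p\ge5$, the $p$-th power of any lift of $1+E_{12}$ is $1+pE_{12}$ modulo $\m^2$. So the assertion holds modulo $\m^2$. It follows in general on taking commutators, since $[\ad,\ad]=\ad$.

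Let $L_0$ be the field cut out by $\rhobar$ and $\omega$, and $L$ the field cut out by $\rho$ and $\chi$. Choose cocycles $\xi_1,\dots,\xi_h$ giving a basis of $H^1(G_T,M)$. The group $\Gal(L_0/K)$ contains $\SL_n(\F)$ with index prime to $p$, so $H^1(\Gal(L_0/K),M)=0$. Thus $(\xi_i):G_{L_0}\to M^h$ is surjective. It remains surjective on $G_L$, because $\Gal(L/L_0)$ is filtered by copies of $\ad$ and of the trivial module.

Given $f\in\m$, multiply $\sigma_0$ by an element of $G'$ whose image is $\mathrm{diag}(u,u^{-1},1,\dots,1)$ in an eigenbasis for $\rho(\sigma_0)$. For suitable $u\in1+\m$ we obtain $\sigma$ with $\alpha_1(\sigma)/\alpha_2(\sigma)-\chi(\sigma)=f$. By hypothesis (3), $M/(\sigma-1)M\cong\F$. After multiplying $\sigma$ by an element of $G_L$, we may assume that $\xi_i(\sigma)$ has image $\mu(\xi_i)$ in this quotient for all $i$. Now choose primes with a Frobenius element close to $\sigma$.
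\end{proof}

We fix a finite set $S$ of finite places, containing those above $p$ and those where $\rhobar$ or $\psi$ ramifies, such that $H^1(G_S,M)\to\prod_{v\in S}H^1(G_v,M)$ is injective. By Lemma \ref{cheb}, every sufficiently large set has this property. By Poitou--Tate duality, $H^2(G_T,\ad)\to\prod_{v\in T}H^2(G_v,\ad)$ is then injective for all $T\supset S$.

\begin{lemma}\label{oneprime}
Let $T\supset S$, let $B'\to B$ be a small extension, and let $\rho_B:G_T\to\GL_n(B)$ be a lift of $\rhobar$. For $v\in T$ let $r_v$ be a lift of $\rho_B|_{G_v}$ to $B'$. There is a form $\mu$ with the following property. For every nice $w$ of type $\mu$, the representation $\rho_B$ has a lift $G_{T\cup\{w\}}\to\GL_n(B')$ whose restriction to $G_v$ is conjugate to $r_v$ under $1+\epsilon M_n(\F)$ for all $v\in T$.
\end{lemma}
\begin{proof}
The obstruction to lifting $\rho_B$ on $G_T$ is locally trivial, so a lift exists. It differs from the $r_v$ by an element $z\in\bigoplus_{v\in T}H^1(G_v,\ad)$. Put $\mu(\xi)=\sum_{v\in T}\langle z_v,\xi\rangle_v$, using the local Tate pairings. By Poitou--Tate duality, $z$ comes from $H^1(G_{T\cup\{w\}},\ad)$ if it is orthogonal to the classes in $H^1(G_{T\cup\{w\}},M)$ which vanish at $w$. These classes form $\ker\mu$.
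\end{proof}

\section{Local conditions and level raising}\label{raising}
A \emph{level} is a finite set $Q$ of nice primes outside $S$. We put $R_Q=R(S\cup Q)/(f_v:v\in Q)$. For a further nice prime $w$ we put $R_{Q,w}=R(S\cup Q\cup\{w\})/(f_v:v\in Q)$, so that
\[R_Q=R_{Q,w}/(N_w),\qquad R_{Q\cup\{w\}}=R_{Q,w}/(f_w).\]

\subsection{Presentations}\label{pres}
Let $\Lambda$ be the completed tensor product of the lifting rings at the places in $S$. For $a\ge0$ put
\[P=\Lambda[[y_1,\dots,y_a]],\qquad \kappa=(n^2-1)\#S+\sum_{v|\infty}h^0(G_v,\ad),\qquad m=a+\kappa.\]
Each $P$-algebra carries a tautological lift of $\rhobar|_{G_v}$ for $v\in S$.

Let $B=P/\jf$. A \emph{framed surjection} $\varphi:R_Q\to B$ is a surjection of $\OO$-algebras, with a representative $\rho_B$ of the resulting deformation and matrices $\gamma_v\in1+M_n(\m_B)$, for $v\in S$, which conjugate $\rho_B|_{G_v}$ to the tautological lift. If $\varphi$ is an isomorphism we call it a \emph{presentation}, and write $R_Q=P/\jf$. Presentations exist for all large $a$.

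Suppose that the $P$-algebra $B'$ is a small extension of $B$. For $v\in S$, a lift of $\rho_B|_{G_v}$ to $B'$ is \emph{admissible} if some lift of $\gamma_v$ conjugates it to the tautological lift. For $v\in Q$ it is \emph{admissible} if $f_v=0$. Admissible local lifts always exist. A global lift is admissible if it is so at every place of $S\cup Q$.

For $\lambda\in\Hom(\jf/\m_P\jf,\F)$ we have a small extension
\[B_\lambda=(P\oplus\F\epsilon)/\{j-\lambda(j)\epsilon:j\in\jf\}\]
of $B$. Fix a subspace $V$ of $\Hom(\jf/\m_P\jf,\F)$ containing the restrictions of all $\OO$-derivations $P\to\F$. By a \emph{pair} we mean an element $\lambda\in V$ together with an admissible lift $\varphi':R_Q\to B_\lambda$ of $\varphi$. The pair is \emph{trivial} if $\varphi'(\ker\varphi)=0$.

A trivial pair comes from a section $B\to B_\lambda$. Sections have the form $b\mapsto b-D(b)\epsilon$, for an $\OO$-derivation $D:P\to\F$ with $D|_\jf=\lambda$. Admissibility says that the cocycle of $G_v$ defined by $D$ is a coboundary for each $v\in S$. So trivial pairs correspond bijectively to the derivations with this property, which we call \emph{inner}.

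\begin{lemma}\label{count}
There is a subspace $H\subset H^1(G_{S\cup Q},M)$ such that:
\begin{enumerate}
\item The number of pairs is $(\#\F)^{\dim V+\dim H-m}$ times the number of trivial pairs.
\item If $w\notin S\cup Q$ is nice and some element of $H$ is non-zero at $w$, then for $\lambda\in V$ every admissible lift $R_{Q,w}\to B_\lambda$ of $\varphi$ is unramified at $w$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\mathrm{Sel}\subset H^1(G_{S\cup Q},\ad)$ consist of the classes which vanish at $S$ and are tangent to $f_v=0$ at $v\in Q$. Let $\mathrm{Sel}^*\subset H^1(G_{S\cup Q},M)$ be the dual Selmer group. By Lemma \ref{nice} the condition at $v\in Q$ has dimension $h^0(G_v,\ad)$, so the Greenberg--Wiles formula gives
\[\dim\mathrm{Sel}-\dim\mathrm{Sel}^*=-\sum_{v\in S\cup\infty}h^0(G_v,\ad).\]

The ring $P/\bigcap_{\lambda\in V}\ker\lambda$ is an extension of $B$ by $V^\vee$. As in Lemma \ref{oneprime}, $\rho_B$ lifts to it on $G_{S\cup Q}$. Comparing such a lift with admissible local lifts gives classes $z_v(\lambda)\in H^1(G_v,\ad)$ which are linear in $\lambda$. Define a pairing $V\times\mathrm{Sel}^*\to\F$ by
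\[(\lambda,\xi)=\sum_{v\in S\cup Q}\langle z_v(\lambda),\xi\rangle_v,\]
and let $H$ be its right kernel. By Poitou--Tate duality, $\lambda$ belongs to a pair exactly when it lies in the left kernel. The possible $\varphi'$ then form a torsor under $\mathrm{Sel}$. The left kernel has dimension $\dim V-\dim\mathrm{Sel}^*+\dim H$. The inner derivations form a space of dimension $a+\sum_{v\in S}(n^2-1-h^0(G_v,\ad))$. Combining these formulae gives (1).

In (2), the given lift differs from the one chosen above by a class $c\in H^1(G_{S\cup Q\cup\{w\}},\ad)$. For $\xi\in H$, global reciprocity gives $\langle c,\xi\rangle_w=\pm(\lambda,\xi)=0$. By assumption some such $\xi$ spans the line $H^1_{\mathrm{ur}}(G_w,M)$, so $c$ is unramified at $w$.
\end{proof}

\begin{corollary}\label{relations}
Let $R_Q=P/J$ be a presentation. Then $J$ can be generated by $m$ elements. If it can be generated by fewer, there is a form $\mu$ such that $N_w=0$ in $R_{Q,w}$ for every nice $w$ of type $\mu$.
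\end{corollary}
\begin{proof}
Take $V=\Hom(J/\m_PJ,\F)$. All pairs are trivial, so $\dim V+\dim H=m$. If $H\ne0$, choose $\mu$ non-zero on $H$. If $N_w$ were non-zero, $R_{Q,w}/\m N_w$ would be a small extension of $R_Q$. Lifting the $\gamma_v$ and the $y_i$ identifies it with some $B_\lambda$, contradicting Lemma \ref{count}(2).
\end{proof}

\subsection{Local conditions}
Fix a separated rigid space $\TT$, and put $X_\Lambda=\prod_{v\in S}X_v$.

\begin{definition}
A \emph{local condition} is a reduced, irreducible, closed subspace $Z\subset X_\Lambda\times\TT$, defined over some $E$, such that:
\begin{itemize}
\item $Z$ is stable under conjugation, at each $v\in S$, by matrices with trivial reduction;
\item the fibres of $Z\to X_\Lambda$ are zero-dimensional.
\end{itemize}
Its \emph{expected dimension} is $e(Z)=\dim Z-\kappa$.
\end{definition}

We write $X_T(Z)=X_T\times_{X_\Lambda}Z$, and define $Y_Q(Z)\subset X_{S\cup Q}(Z)$ in the same way using $R_Q$. These spaces do not depend on the choice of bases at $S$. Two points are \emph{linked} (within $Z$) if they lie on the same connected component of $X_{S\cup Q}(Z)$ for some level $Q$.

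A presentation identifies $Y_Q(Z)$ with the zero locus of $m$ functions on $Z\times\D^a$, where $\D$ is the open unit disc. Hence every irreducible component of $Y_Q(Z)$ has dimension at least $e(Z)$.

Put $Z^0=Z$. Let $Z^{j+1}\subset Z^j$ be the reduced closed subspace where $Z^j$ is singular or $Z^j\to X_\Lambda$ is not injective on tangent spaces. It is stable under conjugation. It is nowhere dense in $Z^j$, since the fibres are zero-dimensional and the characteristic is zero. A point of $Y_Q(Z)$ is \emph{regular} if it lies over $Z\setminus Z^1$ and its tangent space has dimension $e(Z)$. Regular points are smooth, and they form an open subset.

An \emph{arc} through $x\in Y_Q(Z)(E)$ is a map from a closed disc over $E$ to $Y_Q(Z)$, taking $0$ to $x$, along which some element of $R_Q$ has non-zero derivative at $0$. If $e(Z)\ge1$ there is an arc through every regular point.

\begin{lemma}\label{raise}
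Let $x_i\in Y_{Q_i}(Z_i)(E)$ be finitely many points, each with an arc, and let $T$ contain $S$ and the $Q_i$. Suppose that $f\in\m_{R(T)}$ vanishes at every $x_i$. For any $\mu$ there is a nice prime $w$ of type $\mu$, with $f_w$ arbitrarily close to $f$, such that on each arc $f_w$ has a simple $E$-rational zero $x_i'$ arbitrarily close to $x_i$.

The point $x_i'$ lies in $Y_{Q_i\cup\{w\}}(Z_i)$ and is linked to $x_i$. It is regular there if $x_i$ is regular.
\end{lemma}
\begin{proof}
Let $I\subset R(T)$ be the ideal of elements vanishing at all the $x_i$. By the Chinese remainder theorem, $I[1/p]$ surjects onto the cotangent space at each of the corresponding maximal ideals of $R(T)[1/p]$. So differentiation along each arc is non-zero on $I$, and some $b\in I$ has non-zero derivative along every arc. Replacing $f$ by $f+p^sb$ for a suitable large $s$, we may assume that $f$ has a simple zero at the centre of each arc. Now apply Lemma \ref{cheb} and Hensel's lemma.

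If $x_i$ is regular, we may assume that $x_i'$ is regular at level $Q_i$. Dropping the equation $N_w=0$ increases the dimension of the tangent space by at most one. Imposing $f_w=0$ then decreases it by one.
\end{proof}

We do not know that $Y_Q(Z)$ has any regular points, but we can create them by raising the level.

\begin{proposition}\label{regular}
For $i=1,2$ let $x_i\in Y_Q(Z_i)$, with $e(Z_i)\ge1$. There are a level $Q'\supset Q$ and regular points $x_i'\in Y_{Q'}(Z_i)$ linked to the $x_i$.
\end{proposition}
\begin{proof}
For $x\in Y_Q(Z)$, let $j(x)$ be the index $j$ such that $x$ lies over $Z^j\setminus Z^{j+1}$, and let $t(x)=\dim T_xY_Q(Z^j)$. Replace $(Q,x_1,x_2)$ by a level containing $Q$ and two linked points for which $(j(x_1),t(x_1),j(x_2),t(x_2))$ is lexicographically minimal. By semicontinuity, $j$ and $t$ are constant near each $x_i$. We may therefore move $x_i$ to a smooth point of $Y_Q(Z_i)^{\mathrm{red}}$, and there is then an arc through it.

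Suppose that the $x_i$ are not both regular. Let $x$ be the first which is not, let $Z$ be its local condition, and put $j=j(x)$. Choose a presentation $R_Q=P/J$ and minimal generators $g_1,\dots,g_{m'}$ of $J$. Near $x$, the space $Z^j\times\D^a$ is smooth of dimension at most $m+e(Z)$, with equality only for $j=0$. Also $t(x)\ge e(Z)$, because $Y_Q(Z)$ and $Y_Q(Z^j)$ have the same points near $x$. As $x$ is not regular, either $m'<m$ or the $dg_i$ are dependent on $T_x(Z^j\times\D^a)$.

We claim that there is a form $\mu$ with the following property: for all $x'\in Y_Q(Z)$ in a fixed neighbourhood of $x$, and all nice $w$ of type $\mu$, we have $dN_w=0$ on the tangent space at $x'$ of the space defined by $R_{Q,w}$ and $Z^j$. If $m'<m$ this follows from Corollary \ref{relations}.

Otherwise, after reordering, there is a relation $\sum c_idg_i=0$ at $x$ with $c_1=1$ and $|c_i|\le1$. As $t$ is constant, there is a relation of the same form at every $x'$ near $x$. Define $\lambda$ by $\lambda(g_1)=1$ and $\lambda(g_i)=0$ for $i>1$. This is not the restriction of an inner derivation. Indeed, such a derivation lifts to a derivation $\tilde D:P\to P$ which is a combination of infinitesimal conjugations and the $\partial/\partial y_i$. This is tangent to $Z^j\times\D^a$, whereas $\sum c_i\tilde D(g_i)(x)$ would be a unit.

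Lemma \ref{oneprime}, with $B=R_Q$, gives $\mu$ such that for $w$ of type $\mu$ there is an admissible lift $R_{Q,w}\to B_\lambda$. By the previous paragraph it is ramified at $w$, and hence surjective. Lifting the $\gamma_v$ and the $y_i$, we lift $P\to B_\lambda$ to a map $P\to R_{Q,w}$. It takes $g_i$ to $a_iN_w$, where $a_1$ is a unit and the other $a_i$ lie in the maximal ideal. On tangent vectors at $x'$ we get
\[0=\sum c_idg_i=\Big(\sum c_ia_i(x')\Big)dN_w.\]
The coefficient is a unit, which proves the claim.

Apply Lemma \ref{raise} to $x_1$ and $x_2$ with this $\mu$ and $f=0$. By the claim, $T_{x'}Y_{Q\cup\{w\}}(Z^j)$ is the kernel of the non-zero form $df_w$ on $T_{x'}Y_Q(Z^j)$. Thus $t$ has dropped at $x'$. If $x=x_2$, the point $x_1$ remains regular. This contradicts minimality.
\end{proof}

\section{Prescribing the equations}\label{equations}
\begin{theorem}\label{prescribe}
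Fix a presentation of $R_Q$ as a quotient of $P$. Let $r\ge0$, and for $1\le i\le r$ let $x_i\in Y_Q(Z_i)(E)$ be regular, with $e(Z_i)\ge1$. Assume that evaluation $x:P[1/p]\to E^r$ at these points is surjective. Let $g_1,\dots,g_m\in\m_P$ vanish at the $x_i$ and minimally generate an ideal $J$.

Then there are a level $Q'\supset Q$, a presentation $R_{Q'}=P/(g_1',\dots,g_m')$ with each $g_j'$ arbitrarily close to $g_j$, and regular points $x_i'\in Y_{Q'}(Z_i)(E)$ which are linked to the $x_i$ and arbitrarily close to them in $Z_i\times\D^a$.
\end{theorem}
\begin{proof}
Let $O=x(P)$, an open subring of $\OO_E^r$. If $r=0$, take instead $O=\F$ and let $x$ be the reduction map. Put $\mathfrak n=\ker(P\to O)$. For a large integer $s$ put
\[\af=(p^s)+\mathfrak n^s,\qquad A=P/(J+\af),\qquad V=\Hom\big((J+\af)/(\m_PJ+\af),\F\big).\]
The ideal $\af$ is open and contained in $\m_P^s$. By the Artin--Rees lemma, $\dim V=m$.

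Let $B$ be a quotient of $A$ through which $A\to O/p^s$ factors. A \emph{realisation} of $B$ consists of a level $Q'\supset Q$, a framed surjection $\varphi:R_{Q'}\to B$, and regular points $x_i'\in Y_{Q'}(Z_i)(E)$ linked to the $x_i$, such that:
\begin{itemize}
\item the map $x':R_{Q'}\to E^r$ takes values in $O$, and agrees with $\varphi$ in $O/p^s$;
\item the $\TT$-coordinate of $x_i'$ lies in a prescribed neighbourhood of that of $x_i$.
\end{itemize}
These conditions are open in the $x_i'$. By Nakayama's lemma they imply that $x'(R_{Q'})=O$. The given data realise $O/p^s$.

\medskip\noindent\emph{Step 1: realising $A$.}
It is enough to pass from a realisation of $B$ to one of $B'$, where $B'\to B$ is a small extension of quotients of $A$. By Lemma \ref{cheb}, choose a nice prime $w_0$ such that $f_{w_0}$ is killed by every homomorphism $R(S\cup Q')\to B'$. Put $u_0=\epsilon$.

For $j\ge1$ we construct distinct nice primes $w_j$ with $f_{w_j}(\rho_B)=0$, and admissible lifts $\rho_j$ of $\rho_B$ to $B'$ which are unramified outside $S\cup Q'\cup\{w_j\}$. Writing $u_j=f_{w_j}(\rho_j)\in\F\epsilon$, we require:
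\begin{enumerate}
\item[(a)] $f_{w_i}(\rho_j)=-u_i$ for $0\le i<j$;
\item[(b)] $f_{w_j}(\rho_i)=-u_i$ for $1\le i<j$;
\item[(c)] there is a tuple $x^{(j)}$ of regular $E$-points of level $Q'\cup\{w_j\}$, unramified at $w_j$, and for $1\le i<j$ there is a tuple $x^{(ij)}$ of regular $E$-points of level $Q'\cup\{w_i,w_j\}$. All of these are linked to $x'$ and as close to it as we wish.
\end{enumerate}
Condition (a) for $i=0$ forces $\rho_j$ to be ramified at $w_j$.

Suppose that this has been done for indices less than $j$, and put $T=S\cup Q'\cup\{w_0,\dots,w_{j-1}\}$. Choose admissible local lifts at $S\cup Q'$, and at each $w_i$ an unramified lift with $f_{w_i}=-u_i$. Let $\mu$ be the form given by Lemma \ref{oneprime}. Choose $c_i\in\OO$ with $c_iN_{w_i}(\rho_i)=-u_i$, and put
\[f=\sum_{1\le i<j}c_iN_{w_i}\in R(T).\]
Then $f(\rho_i)=-u_i$ for $1\le i<j$, and $f$ vanishes on $\rho_B$, at $x'$ and at the $x^{(i)}$. Apply Lemma \ref{raise} to these points, $f$ and $\mu$. It gives $w_j$ satisfying (b) and (c). Lemma \ref{oneprime} then gives $\rho_j$ satisfying (a).

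As $\F$ is finite, $u_i=u_j$ for some $1\le i<j$. The lifts of $\rho_B$ to $B'$ form an affine space over $\F$, so $\frac12(\rho_i+\rho_j)$ is an admissible lift. By (a) and (b) it kills $f_{w_i}$ and $f_{w_j}$. It therefore defines a map $R_{Q'\cup\{w_i,w_j\}}\to B'$. The image of $N_{w_i}$ spans $\F\epsilon$, so this is a framed surjection. Together with $x^{(ij)}$, it realises $B'$.

\medskip\noindent\emph{Step 2: removing the non-trivial pairs.}
Apply \ref{pres} with $B=A$ and the space $V$ above. Choose a realisation of $A$ with as few pairs as possible. We claim that all its pairs are trivial.

Suppose that $(\lambda,\varphi')$ is not, and choose $f\in\ker\varphi$ with $\varphi'(f)\ne0$. We have $x'(f)\in p^sO=x'(p^sR_{Q'})$, and $p^s=0$ in $B_\lambda$ because $\lambda(\af)=0$. So we may change $f$ by an element of $p^sR_{Q'}$ and assume that $x'(f)=0$. Since $\dim V=m$, Lemma \ref{count}(1) shows that $H\ne0$. Choose $\mu$ non-zero on $H$.

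Lemma \ref{raise}, applied to a lift of $f$, gives $w$ of type $\mu$ with $\varphi(f_w)=0$ and $\varphi'(f_w)\neq0$. It also gives points which make $R_{Q'\cup\{w\}}\to R_{Q'}/(f_w)\to A$ into a realisation. By Lemma \ref{count}(2), its pairs are the old pairs which kill $f_w$. There are fewer of these, a contradiction.

\medskip\noindent\emph{Step 3: the presentation.}
Lift the $\gamma_v$ and the $y_i$ from $A$ to $R_{Q'}$, giving $\pi:P\to R_{Q'}$. Let $D:R_{Q'}\to\F$ be a derivation which kills $\pi(P)$. Then $\varphi+D\epsilon$ defines a pair with $\lambda=0$. This pair is trivial, so $D$ kills $\ker\varphi+\pi(P)=R_{Q'}$. It follows that $\pi$ is surjective.

Let $J'=\ker\pi\subset J+\af$. If $\lambda\in V$ kills $J'$, then $P\to B_\lambda$ factors through $R_{Q'}$ and defines a pair. Its triviality means that $\lambda=0$. So $J'$ surjects onto $(J+\af)/(\m_PJ+\af)$, and $J'+\af=J+\af$ by Nakayama's lemma. Choose $g_j'\in J'$ congruent to $g_j$ modulo $\af$. These $m$ elements are independent in $J'/\m_PJ'$, so they generate $J'$ by Corollary \ref{relations}. Finally, $x'\circ\pi\equiv x$ modulo $p^sO$, and $s$ is as large as we like.
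\end{proof}

\begin{corollary}\label{exist}
Let $0\le r\le2$, and for $1\le i\le r$ let $x_i\in Y_Q(Z_i)$, with $e(Z_i)\ge1$. Let $Z'$ be a local condition with $e(Z')\ge0$. There is a level $Q'\supset Q$ such that $Y_{Q'}(Z')$ is non-empty and each $x_i$ is linked to a point of $Y_{Q'}(Z_i)$.
\end{corollary}
\begin{proof}
By Proposition \ref{regular} we may assume that the $x_i$ are regular. Choose a presentation with $a\ge1$, a point $z$ of $(Z'\setminus (Z')^1)\times\D^a$, and a field $E$ over which everything is defined. Primitive elements of $E/E_0$ are dense in $E$. So, after moving the $x_i$ along arcs and changing the coordinate $y_1$ of $z$, we may assume that $P[1/p]\to E^{r+1}$ is surjective.

We have $\dim(Z'\times\D^a)\ge m$. By the Chinese remainder theorem there are $g_1,\dots,g_m\in P$ which vanish at all these points and have independent differentials on $T_z(Z'\times\D^a)$. In particular they minimally generate their ideal. Apply Theorem \ref{prescribe}. By the implicit function theorem, the $g_j'$ have a common zero on $Z'\times\D^a$ near $z$.
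\end{proof}

\section{Paths}\label{paths}
Let $Z$ be a local condition with $e(Z)\ge1$. Put $U=Z\times\D^a$ and $d=\dim U$, so that $d>m\ge1$. Given $t=(t_1,\dots,t_d)\in P^d$, let $U^\circ$ be the Zariski open subset where $t:U\to\mathbb A^d$ is \'etale. A tuple of $r$ points of $U^\circ(E)$ is \emph{general} if evaluation $E_0[t]\to E^r$ is surjective. This condition is open and dense. For $g\in P^m$, write $V(g)$ for its zero locus in $U$.

\begin{lemma}\label{curve}
Let $C$ be a smooth connected affinoid curve over $E$, with distinct points $c_1,c_2\in C(E)$ and a map $\gamma:C\to U^\circ$. Let $(z_1,z_2)$ be a general pair sufficiently close to $(\gamma(c_1),\gamma(c_2))$. Then there is $g\in P^m$, vanishing with independent differentials at $z_1$ and $z_2$, with the following property.

There are arbitrarily small neighbourhoods $W_i$ of $z_i$ in $U^\circ$ such that, for every $g'\in P^m$ sufficiently close to $g$, the spaces $V(g')\cap W_1$ and $V(g')\cap W_2$ are polydiscs over $E$ of dimension $d-m$, and lie in the same connected component of $V(g')$.

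If $(z_1,z_2,z_3)$ is a general triple, we may also require that $g(z_3)=0$.
\end{lemma}
\begin{proof}
Pull back the \'etale map $t$ along $(c,b)\mapsto t\gamma(c)+b$. The section over $C\times\{0\}$ given by $\gamma$ extends, by Hensel's lemma, to $C\times\mathbb B$ for a small closed polydisc $\mathbb B$. We obtain
\[\Phi:C\times\mathbb B\to U^\circ,\qquad \Phi(c,0)=\gamma(c),\qquad t\Phi(c,b)=t\gamma(c)+b.\]
By \cite{FM}, $C$ is an affinoid domain in a smooth affine curve $\tilde C$ over $E$ whose coordinate ring is dense in $\OO(C)$. If the $z_i$ are close enough to the $\gamma(c_i)$, there is therefore an algebraic map $u:\tilde C\to\mathbb A^d$, as close as we need to $t\gamma$ on $C$, with $u(c_i)=t(z_i)$.

We perturb $u$ twice, by small multiples of functions vanishing at $c_1$ and $c_2$. First we make $u_1:\tilde C\to\mathbb A^1$ finite, and unramified at $c_1$ and $c_2$. Then we change $u_2$ so that no other point is sent by $u$ to an $E_0$-conjugate of $t(z_1)$ or $t(z_2)$. This is possible because only finitely many points have a relevant value of $u_1$. Replacing $\gamma$ by $c\mapsto\Phi(c,u(c)-t\gamma(c))$, we may now assume that $t\gamma=u$ and $\gamma(c_i)=z_i$. We redefine $\Phi$ accordingly.

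The map $\tilde C\to\mathbb A^d_{E_0}$ is finite. Since $(z_1,z_2)$ is general, its fibre over the closed point $t(z_i)$ is the single reduced point $c_i$, with the same residue field. So it is a closed immersion over a neighbourhood of these two points. As $m\le d-1$, the ideal of its image contains polynomials $g_1,\dots,g_m\in E_0[t]$ with independent differentials at both points. If $z_3$ is given, multiply them by a polynomial which is $1$ at $z_1,z_2$ and $0$ at $z_3$. Finally multiply by a power of $p$, so that $g\in P^m$.

The differentials $dg_j$ are independent along $\gamma$, except at finitely many points of $C$. Remove small open discs around these points. What remains is a connected affinoid $C'$ containing $c_1$ and $c_2$. On it the derivative of $g\Phi(c,b)$ with respect to $b$, at $b=0$, is a surjection $\OO(C')^d\to\OO(C')^m$, and so has a right inverse.

As $g'\to g$ in $P^m$, the functions $g'\Phi$ tend uniformly to $g\Phi$ on $C'\times\mathbb B$. Hensel's lemma in the Banach algebra $\OO(C')$ gives $b\in\OO(C')^d$, tending to zero, with $g'\Phi(c,b(c))=0$. This is a map $C'\to V(g')$ which takes $c_i$ close to $z_i$.

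Finally, $g$ and $d-m$ suitable further coordinates identify a small neighbourhood $W_i$ of $z_i$ with a polydisc centred at the origin. The same holds with $g'$ in place of $g$, once $g'$ is close enough to $g$. Thus $V(g')\cap W_i$ is a polydisc, and it meets the image of $C'$.
\end{proof}

\begin{proposition}\label{irred}
If $e(Z)\ge1$, then any two points $x_1,x_2\in Y_Q(Z)$ are linked.
\end{proposition}
\begin{proof}
By Proposition \ref{regular} we may assume that both points are regular, and we may assume that they are distinct. Fix a presentation. The differentials of elements of $P$ span the cotangent spaces of $U$ at $x_1$ and $x_2$, so we can choose $t$ with $x_1,x_2\in U^\circ$.

The space $U^\circ$ is Zariski open in an irreducible space, and hence connected \cite{Con}. By de Jong's theorem \cite[Theorem 6.1.1]{dJ}, two points of a connected rigid space are joined by a chain of curves. After normalising these curves and enlarging $E$, we obtain points $b_0=x_1,b_1,\dots,b_l=x_2$ in $U^\circ(E)$, such that each consecutive pair has the form $(\gamma(c_1),\gamma(c_2))$ as in Lemma \ref{curve}. Choose open neighbourhoods $\Omega_j\subset U^\circ(E)$ of the $b_j$ so that the lemma applies to every general pair in $\Omega_j\times\Omega_{j+1}$.

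We show that for each $j<l$ there are a level $Q'$, a presentation of $R_{Q'}$ as a quotient of $P$, and a general pair $(x,x')\in\Omega_j\times\Omega_l$ of regular points of $Y_{Q'}(Z)$, linked to $x_1$ and $x_2$ respectively. For $j=0$ it is enough to move $x_1$ and $x_2$ along arcs.

Suppose that we have such a pair for some $j<l-1$. Choose $z\in\Omega_{j+1}$ with $(x,z,x')$ general, and let $g$ be given by Lemma \ref{curve} for this triple. Apply Theorem \ref{prescribe} to $g$ and the points $x,x'$. We obtain a level $Q''$ with $Y_{Q''}(Z)=V(g')$, and regular points of this space which are close to $x$ and $x'$ and linked to them. By Lemma \ref{curve}, the first of these is connected within $V(g')$ to a regular $E$-point close to $z$. This gives the required pair for $j+1$.

For $j=l-1$, apply Lemma \ref{curve} to the pair $(x,x')$ itself, and then Theorem \ref{prescribe}. The two resulting points lie on the same connected component of $V(g')$.
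\end{proof}

\begin{theorem}\label{general}
Let $Z_0,\dots,Z_l$ be local conditions with $e(Z_i)\ge1$. Suppose that each $Z_i\cap Z_{i+1}$ has dimension at least $\kappa$. Then any $x\in Y_Q(Z_0)$ and $y\in Y_Q(Z_l)$ lie on the same connected component of $\bigcup_iX_{S\cup Q'}(Z_i)$, for some level $Q'$.
\end{theorem}
\begin{proof}
For $l=0$ this is Proposition \ref{irred}. Otherwise, let $Z'$ be an irreducible component of $Z_0\cap Z_1$ of dimension at least $\kappa$. It is a local condition, because the group of matrices with trivial reduction is connected. By Corollary \ref{exist}, after enlarging $Q$ and replacing $x$ and $y$ by linked points, there is a point $z\in Y_Q(Z')$. By Proposition \ref{irred}, $x$ is linked to $z$ within $Z_0$. Since $z\in Y_Q(Z_1)$, we conclude by induction on $l$.
\end{proof}

\section{Proof of Theorems \ref{main} and \ref{eigen}}\label{end}
\begin{proof}[Proof of Theorem \ref{main}]
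Take $\TT$ to be a point. By Theorem \ref{local} and hypothesis (4), each irreducible component $Z$ of $X_\Lambda$ is a local condition with
\[e(Z)=(n^2-1)[K:\Q]-\sum_{v|\infty}h^0(G_v,\ad)\ge1.\]
Suppose that $\mathrm{loc}(x)=\mathrm{loc}(y)$, and enlarge $S$ so that $x,y\in X_S$. Their images lie on the same connected component of $X_\Lambda$. This space is Cohen--Macaulay, so by Hartshorne's connectedness theorem \cite{Har} the two images are joined by a chain of irreducible components meeting in codimension one. Theorem \ref{general}, with $Q=\emptyset$, shows that $x$ and $y$ have the same class in $\pi_0(X_\infty)$.

Conversely, take an element of the restricted product. Enlarge $S$ so that it is the unramified component outside $S$, and choose $Z$ inside the corresponding connected component of $X_\Lambda$. By Corollary \ref{exist} with $r=0$, some $Y_Q(Z)$ has a point. This point has the required image under $\mathrm{loc}$, since $X_w$ is connected for $w\in Q$ by Lemma \ref{nice}.
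\end{proof}

\subsection{The eigencurve}\label{eigsetup}
We now assume the hypotheses of Theorem \ref{eigen}, which imply those of Theorem \ref{main}. We take $\psi$ to be the Teichm\"uller lift of $\det\rhobar$, and $\TT$ to be the space of characters of $\Q_p^\times$ which are trivial on the roots of unity. We write $\mathcal R(\delta)$ for the rank one $(\varphi,\Gamma)$-module attached to a character $\delta$, and $\mathrm{nr}(\alpha)$ for the unramified character taking $p$ to $\alpha$. Galois representations are normalised so that a finite slope eigenform $f$ gives a non-zero map $\mathcal R(\mathrm{nr}(a_p(f)))\to D_{\mathrm{rig}}(\rho_f|_{G_p})$ \cite{Kis}.

For $f\in\CC_N$ we can write $\det\rho_f=\psi\eta^{-2}$, for a unique character $\eta$ of the Galois group of the cyclotomic $\mathbb Z_p$-extension. The map
\[f\mapsto\big(\rho_f\otimes\eta,\ \mathrm{nr}(a_p(f))\,\eta|_{\Q_p^\times}\big)\]
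identifies $\CC_N$ with a closed subspace of $X_T\times\TT$, for $T$ containing the primes dividing $Np$.

The trianguline variety $\Xtri\subset X_p\times\TT$ is the Zariski closure of the pairs $(r,\delta)$ for which $r$ is trianguline with parameter $(\delta,\psi\delta^{-1})$, this parameter being regular in the sense of \cite{BHS}. Regularity excludes only countably many $\delta$. By \cite[Th\'eor\`eme 2.6]{BHS}, and twisting to fix the determinant, $\Xtri$ is equidimensional of dimension $5$. The eigencurve maps to it, by density of the points of small slope with regular parameter.

At every point of $\Xtri$ the weight of $\delta$ is a Sen weight of $r$, and there is a non-zero map $\mathcal R(\delta)\to D_{\mathrm{rig}}(r)$ \cite[\S6.3]{KPX}. In particular $r$ is trianguline. If $(\delta_1,\delta_2)$ is the parameter of a triangulation, then $\delta$ is the product of $\delta_1$ or $\delta_2$ with an algebraic character. So the fibres of $\Xtri\to X_p$ are countable, and hence zero-dimensional.

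It follows that each irreducible component $Z$ of $\Xtri\times\prod_{\ell\in S\setminus\{p\}}X_\ell$ is a local condition, with
\[e(Z)=5+3(\#S-1)-(3\#S+1)=1.\]

\begin{lemma}\label{modular}
For such $Z$, every irreducible component of $X_T(Z)$ of positive dimension is contained in some $\CC_{N'}$.
\end{lemma}
\begin{proof}
Let $(\rho,\delta)\in X_T(Z)$. Under our hypotheses, Emerton's theorem \cite[Theorem 1.2.4]{Eme} (see also \cite{Bre}) says that a finitely ramified lift of $\rhobar$ which is trianguline at $p$ has the form $\rho_f\otimes\eta$, for a character $\eta$ and an overconvergent eigenform $f$ of finite slope.

Only countably many points arise from forms $f$ whose weight character has integral derivative. We discard them. For the remaining points the two Sen weights do not differ by an integer, so the maps from $\mathcal R(\delta)$ and $\mathcal R(\mathrm{nr}(a_p(f))\eta)$ to $D_{\mathrm{rig}}(\rho|_{G_p})$ have saturated image.

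If the two images differ, then $\rho|_{G_p}$ is a sum of two characters and $f$ is ordinary. By Ghate and Vatsal \cite[Theorem 3]{GV}, a $p$-distinguished Hida family with large residual image is not split at $p$, so it has only finitely many split members. We discard these countably many points too.

For the remaining points, $\delta=\mathrm{nr}(a_p(f))\eta|_{\Q_p^\times}$. Since $\delta\in\TT$, the character $\eta$ is the product of a character of the cyclotomic $\mathbb Z_p$-extension and a Dirichlet character of conductor prime to $p$. Twisting $f$ by the latter shows that $(\rho,\delta)$ lies in some $\CC_{N'}$.

The $\CC_{N'}$ are countably many closed curves. An irreducible component of positive dimension which they cover, up to a countable set, must be contained in one of them.
\end{proof}

\begin{proof}[Proof of Theorem \ref{eigen}]
Take $S$ to contain the primes dividing $Np$. As in the proof of Theorem \ref{main}, the images of $x$ and $y$ in $\prod_{\ell\in S\setminus\{p\}}X_\ell$ are joined by a chain of irreducible components meeting in codimension one. Take their products with the given component of $\Xtri$, and apply Theorem \ref{general}. We obtain a finite chain of irreducible components joining $x$ to $y$. By Lemma \ref{modular} they all lie in a single $\CC_{N'}$.
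\end{proof}

\begin{lemma}\label{unip}
Let $K$ be any number field, let $n=2$ and let $v\nmid p$. The points of $X_v$ at which inertia acts unipotently lie on a single connected component.
\end{lemma}
\begin{proof}
If $\rhobar|_{G_v}$ is ramified, these points are the minimally ramified lifts, whose lifting ring is formally smooth \cite[\S2.4.4]{CHT}. Otherwise, suppose that a generator of tame inertia acts by $1+N$. Replacing $N$ by $sN$, with $|s|\le1$, joins our point to the polydisc of unramified lifts.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
By Lemma \ref{unip}, the conditions of Theorem \ref{eigen} away from $p$ hold for any two points of $\CC$. The characteristic polynomials of inertia are locally constant on $X_\ell$. Together with Lemma \ref{nice}, this shows that inertia acts unipotently at every $\ell\neq p$ along the chains constructed above. Their classical points, which are Zariski dense, therefore have squarefree tame conductor. So the chains lie in $\CC$, and it remains to check the condition at $p$. For this we use the following observation: an irreducible family of trianguline lifts with non-constant parameter maps into a single irreducible component of $\Xtri$.

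(1) The residual $U_p$-eigenvalue determines an unramified line in $\rhobar|_{G_p}$. The lifts preserving a line above it form a formally smooth problem, because the ratio of the two residual characters is neither $1$ nor $\omega$. This family contains both points.

(2) Here $\rhobar|_{G_p}$ is irreducible. By Fontaine--Laffaille theory \cite{FL}, the crystalline representations of weight $k$ with Frobenius polynomial $X^2-aX+p^{k-1}$, for $|a|<1$, form a family with this reduction. Pull it back to the annulus $|p|^{k-1}<|\alpha|<1$ by $a=\alpha+p^{k-1}/\alpha$. This gives an irreducible trianguline family which contains both refinements of $f$.

(3) The loci of slope zero and of positive slope are non-empty, open and closed. The first is connected by (1). By \cite[Theorem 1.3 and \S1.15]{LTXZ}, in every weight each non-ordinary irreducible component of the spectral curve has the same set of slopes as the whole non-ordinary part. For $N|N'$, the critical $p$-stabilisation of $f$ is a point of $\CC_{N'}$ of weight $k$ and slope $k-1$. Each irreducible component of $\CC_{N'}$ surjects onto one of the spectral curve. So each non-ordinary component contains a point $g$ of weight $k$ and slope $k-1$.

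If $g$ were in the image of $\theta^{k-1}$, then $\rhobar|_{G_p}$ would have a ramified subrepresentation as well as an unramified one, and would be split. So $g$ is classical \cite[Corollary 7.2.1]{Col}. It is therefore the critical $p$-stabilisation of an ordinary form of level prime to $p$. The ordinary crystalline lifts of weight $k$ form a formally smooth family, since $\omega^{k-1}\neq1,\omega$. None of them is split, so their refinements of slope $k-1$ are non-critical and define a family of triangulations. All the points $g$ thus lie over one irreducible component of $\Xtri$, and Theorem \ref{eigen} joins them.
\end{proof}

\begin{thebibliography}{99}
\bibitem{BIP} G. B\"ockle, A. Iyengar and V. Pa\v{s}k\=unas. On local Galois deformation rings. \emph{Forum Math. Pi} 11, 2023.
\bibitem{Bre} C. Breuil. Correspondance de Langlands $p$-adique, compatibilit\'e local-global et applications. \emph{Ast\'erisque} 348, 2012.
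\bibitem{BHS} C. Breuil, E. Hellmann and B. Schraen. Une interpr\'etation modulaire de la vari\'et\'e trianguline. \emph{Math. Ann.} 367, 2017.
\bibitem{Buz} K. Buzzard. Eigenvarieties. In \emph{$L$-functions and Galois representations}, Cambridge, 2007.
\bibitem{CHT} L. Clozel, M. Harris and R. Taylor. Automorphy for some $l$-adic lifts of automorphic mod $l$ Galois representations. \emph{Publ. Math. IH\'ES} 108, 2008.
\bibitem{Col} R. Coleman. Classical and overconvergent modular forms. \emph{Invent. Math.} 124, 1996.
\bibitem{CM} R. Coleman and B. Mazur. The eigencurve. In \emph{Galois representations in arithmetic algebraic geometry}, Cambridge, 1998.
\bibitem{Con} B. Conrad. Irreducible components of rigid spaces. \emph{Ann. Inst. Fourier} 49, 1999.
\bibitem{dJ} A. J. de Jong. Crystalline Dieudonn\'e module theory via formal and rigid geometry. \emph{Publ. Math. IH\'ES} 82, 1995.
\bibitem{Eme} M. Emerton. Local-global compatibility in the $p$-adic Langlands programme for $\GL_{2/\Q}$. Preprint, 2011.
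\bibitem{EPW} M. Emerton, R. Pollack and T. Weston. Variation of Iwasawa invariants in Hida families. \emph{Invent. Math.} 163, 2006.
\bibitem{FL} J.-M. Fontaine and G. Laffaille. Construction de repr\'esentations $p$-adiques. \emph{Ann. Sci. \'ENS} 15, 1982.
\bibitem{FM} J. Fresnel and M. Matignon. Sur les espaces analytiques quasi-compacts de dimension 1 sur un corps valu\'e complet ultram\'etrique. \emph{Ann. Mat. Pura Appl.} 145, 1986.
\bibitem{GV} E. Ghate and V. Vatsal. On the local behaviour of ordinary $\Lambda$-adic representations. \emph{Ann. Inst. Fourier} 54, 2004.
\bibitem{Gro} B. Gross. A tameness criterion for Galois representations associated to modular forms (mod $p$). \emph{Duke Math. J.} 61, 1990.
\bibitem{GHTT} R. Guralnick, F. Herzig, R. Taylor and J. Thorne. Adequate subgroups. Appendix to J. Thorne, On the automorphy of $l$-adic Galois representations with small residual image. \emph{J. Inst. Math. Jussieu} 11, 2012.
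\bibitem{Har} R. Hartshorne. Complete intersections and connectedness. \emph{Amer. J. Math.} 84, 1962.
\bibitem{Ior} A. Iorga. Murphy's law for Galois deformation rings. arXiv:2310.07105.
\bibitem{KPX} K. Kedlaya, J. Pottharst and L. Xiao. Cohomology of arithmetic families of $(\varphi,\Gamma)$-modules. \emph{J. Amer. Math. Soc.} 27, 2014.
\bibitem{KLR} C. Khare, M. Larsen and R. Ramakrishna. Constructing semisimple $p$-adic Galois representations with prescribed properties. \emph{Amer. J. Math.} 127, 2005.
\bibitem{KR} C. Khare and R. Ramakrishna. Finiteness of Selmer groups and deformation rings. \emph{Invent. Math.} 154, 2003.
\bibitem{Kis} M. Kisin. Overconvergent modular forms and the Fontaine--Mazur conjecture. \emph{Invent. Math.} 153, 2003.
\bibitem{KM} J. Kramer-Miller. $p$-adic $L$-functions on Hida families. arXiv:1507.01814.
\bibitem{LTXZ} R. Liu, N. X. Truong, L. Xiao and B. Zhao. Slopes of modular forms and geometry of eigencurves. arXiv:2302.07697.
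\bibitem{New} J. Newton. Level raising and completed cohomology. arXiv:1008.1487.
\bibitem{Oza} M. Ozaki. Construction of maximal unramified $p$-extensions with prescribed Galois groups. \emph{Invent. Math.} 183, 2011.
\bibitem{Pau} A. Paulin. Failure of the local to global principle in the eigencurve. arXiv:1001.2051.
\bibitem{Ram} R. Ramakrishna. Deforming Galois representations and the conjectures of Serre and Fontaine--Mazur. \emph{Ann. of Math.} 156, 2002.
\bibitem{Sho} J. Shotton. The Breuil--M\'ezard conjecture when $l\neq p$. \emph{Duke Math. J.} 167, 2018.
\end{thebibliography}
\end{document}
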